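# Exact Designs from Constrained Approximate Designs: A Kadison–Singer Theorem under Quotas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of turning a constrained approximate allocation into an actual sample. We show that, under nested quotas or any matroid constraint, every approximate allocation is the mean of feasible exact allocations that all have nearly the same Fisher information matrix. If one subject has leverage at most $\varepsilon$ and information of rank at most $R$, the relative error is $O(\sqrt{\gamma}+\gamma)$ with $\gamma=\varepsilon\log(2RK)$, simultaneously for $K$ models or parameter values. It does not depend on the numbers of parameters, strata or quotas. Any number of further linear constraints are met up to an additive error that is independent of the sample size. The result extends the Marcus–Spielman–Srivastava theorem, up to constants, to all matroids, and it is proved by a round-off algorithm with polynomially many moves. We apply it to generalized linear and multinomial logit models, and show that neither the square root nor the logarithm can be improved in general.

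*Key words and phrases:* Constrained sampling, Exact design, Kadison–Singer problem, Matroid, Multinomial logit model, Round-off algorithm

## 1. Introduction

Suppose that a study can pay for $n$ participants, to be drawn from $m$ categories of volunteers. Each category has limited capacity, each site has a quota, and each volunteer can receive only one treatment. Huang, Tong and Yang (2022) proposed choosing the participants by optimal design. Their constrained lift-one algorithm finds a D-optimal *approximate* allocation, in which the numbers of participants are real numbers. The investigators, however, need integers. The greedy round-off in that paper comes with no efficiency guarantee, and its loss need not vanish as $n$ grows (Example 2). We ask whether the information promised by the approximate allocation can be delivered by a sample that obeys the constraints.

The classical answer is efficient rounding (Pukelsheim and Rieder, 1992). Its loss bound is the support size divided by $n$, which is uninformative when the categories are fine. It also ignores quotas, and Filová and Harman (2020) note the lack of rounding procedures for general constraints. For information matrices of rank one, Allen-Zhu et al. (2021) and Lau and Zhou (2022) obtain efficiency close to one under a size constraint or large budget constraints. Under partition and matroid constraints, a constant D-efficiency is now attainable in rank one (Sun and Vondrák, 2026; Bansal and Xu, 2026b; arXiv:2612.36209). A- and E-optimal designs are hard to approximate under such constraints (Bansal and Xu, 2026a). These recent results allow a single subject to be arbitrarily influential. We study the complementary case, in which each subject has small leverage.

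Even then the question is delicate, because with quotas of size one it contains the Kadison–Singer problem. That problem was solved by Marcus, Spielman and Srivastava (2015), and Kyng, Luh and Song (2020) gave a rounding version. Cohen (2016) and Brändén (2018) allowed higher rank under a trace bound. These theorems concern independent choices. Anari and Oveis Gharan (2014) obtained an upper bound for strongly Rayleigh distributions, which not every matroid supports. For general matroids, Harvey and Olver (2014) obtained matrix Chernoff bounds, which deteriorate with the logarithm of the number of parameters.

In this paper we remove the dependence on dimension for every matroid (Theorem 1). The same rounding handles information matrices of any rank and overlapping side constraints. It also preserves the prescribed inclusion probabilities. To our knowledge, the dimension-free bound for general matroids is new even in rank one.

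Several ingredients are borrowed:

- rounding one binary digit at a time (Lovász, Spencer and Vesztergombi, 1986);
- protecting only the large constraints (Beck and Fiala, 1981; Király, Lau and Singh, 2012);
- martingale moves as in the cube method (Deville and Tillé, 2004), with the covariance condition of Bansal and Garg (2017) and Bansal (2019);
- a resolvent barrier (Batson, Spielman and Srivastava, 2012) with a reserve for future variance, in the spirit of Lehner (1999).

We also recall potentials of the last kind from 2026 preprints on the unconstrained algorithmic Kadison–Singer problem, by Ezeunala and Jiang and by Kathuria, the latter including bounds logarithmic in the rank. We cite these from memory, use none of their results, and claim no priority for the unconstrained case.

Two features of our potential give the present theorem. First, the reserve does not vanish as a coordinate approaches an integer. As a result no coordinate ever has to jump, and linear constraints can be preserved. Second, the reserve is measured by Kiefer's $\Phi_k$-criterion, which yields the square root of the logarithm of the rank.

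Section 2 states the results and Section 3 gives the algorithm. Sections 4 and 5 treat generalized linear and multinomial logit models. All proofs are in the Supplementary Material.

## 2. Constrained Exact Allocation

Let $\mathbf F_i\succeq0$ be the $p\times p$ information matrix of one subject in category $i\in[m]=\{1,\dots,m\}$. For an approximate allocation $\mathbf w$, put $\mathbf z=n\mathbf w$ and
$$\mathbf F(\mathbf z)=\sum_i z_i\mathbf F_i,\qquad z(U)=\sum_{i\in U}z_i .$$
We write $\|\cdot\|$ for the spectral norm, and $\|\mathbf A\|_k=(\operatorname{tr}\mathbf A^k)^{1/k}$ for $\mathbf A\succeq 0$.

Let $\mathcal B\subseteq\{\mathbf z\ge0: z([m])=n\}$ be defined by finitely many linear constraints. We call $\mathcal B$ a *quota polytope* if at every $\mathbf z\in\mathcal B$ there are disjoint subsets of $[m]$, called *blocks*, with two properties: $z(U)$ is an integer for each block $U$, and the indicator vectors of the blocks span the coefficient vectors of all constraints that are tight at $\mathbf z$.

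**Lemma 1.** *The following are quota polytopes:*

*(i) the allocations obeying integer lower and upper bounds on $z(U)$, for $U$ in a family of sets any two of which are nested or disjoint;*

*(ii) the set $\{\mathbf z: z(U)\le f(U)\text{ for all }U,\ z([m])=n\}$, where $f$ is integer-valued, nondecreasing and submodular, $f(\emptyset)=0$ and $f([m])=n$. This includes the base polytope of every matroid.*

All other linear constraints are called *side constraints*. We collect their coefficients in the rows of a matrix $\mathbf G=(g_{ai})$ and put $\Delta=\max_i\sum_a|g_{ai}|$.

**Example 1.** In a multi-site trial, let a category be a pair (volunteer, dose). The rule of at most one dose per volunteer, together with site quotas, defines a quota polytope. Targets for dose totals, gender and age group cut across sites. They are side constraints with $\Delta=3$, however many levels these factors have. □

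**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $\mathcal B$ be a quota polytope and $\mathbf z\in\mathcal B$. Let $\mathbf A_1,\dots,\mathbf A_m\succeq0$ be $p\times p$ matrices with $\sum_i z_i\mathbf A_i\preceq\mathbf I$. Suppose that an integer $k\ge1$ and a number $\gamma>0$ satisfy*
$$k\|\mathbf A_i\|_k\le\gamma\qquad\text{whenever } z_i\notin\mathbb Z .$$
*Then there is a random integer vector $\mathbf n$ such that:*

*(i) every outcome lies in $\mathcal B$, has $n_i\in\{\lfloor z_i\rfloor,\lceil z_i\rceil\}$ for all $i$, and satisfies $\|\mathbf G(\mathbf n-\mathbf z)\|_\infty\le16\Delta$;*

*(ii) every outcome satisfies*
$$\Big\|\sum_i(n_i-z_i)\mathbf A_i\Big\|\le\delta(\gamma):=C(\sqrt\gamma+\gamma);$$

*(iii) $E\mathbf n=\mathbf z$ and $\operatorname{Cov}(\mathbf n)\preceq8\operatorname{diag}\{\pi_i(1-\pi_i)\}$, where $\pi_i=z_i-\lfloor z_i\rfloor$.*

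By (i), side inequalities that $\mathbf z$ satisfies with margin $16\Delta$ hold exactly for $\mathbf n$. If each category is one volunteer, (iii) says that $\mathbf n$ is a probability sample with inclusion probabilities $z_i$. Its Horvitz–Thompson estimators have at most eight times their variance under Poisson sampling, whatever the responses are.

For a model with $\mathbf F(\mathbf z)\succ0$, define the *leverage* and the G-efficiency by
$$\varepsilon=\max_{i:\,z_i\notin\mathbb Z}\lambda_{\max}\{\mathbf F(\mathbf z)^{-1}\mathbf F_i\},\qquad e_G=\frac{p}{\max_i\operatorname{tr}\{\mathbf F(\mathbf w)^{-1}\mathbf F_i\}} .$$

**Corollary 1.** *Consider $K$ models, each with leverage at most $\varepsilon$ and with all $\mathbf F_i$ of rank at most $R$. There is an $\mathbf n$ satisfying (i) and (iii) such that, for every outcome and all $K$ models,*
$$(1-\delta)\,\mathbf F(\mathbf z)\preceq\mathbf F(\mathbf n)\preceq(1+\delta)\,\mathbf F(\mathbf z),\tag{2.1}$$
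*where $\delta=\delta\big(e\,\varepsilon\lceil\log(2RK)\rceil\big)$. For a single model of any rank, one may instead take $\delta=\delta\big(p/(ne_G)\big)$.*

Inequality (2.1) gives efficiency at least $1-\delta$ relative to $\mathbf z$ under every isotonic, positively homogeneous criterion. This includes D-, A-, E- and c-optimality. If $\mathbf z$ is optimal, the same bound holds relative to the best feasible exact allocation. In particular, a sample size of order $p/(e_G\delta^2)$ suffices for any $\delta\le1$, however numerous and small the quotas are.

For smooth criteria the loss is of order $\varepsilon$ rather than $\sqrt\varepsilon$.

**Theorem 2.** *Let $\mathbf n$ satisfy (iii). Consider any model with leverage $\varepsilon$ for which $\mathbf F(\mathbf n)\succeq\beta\,\mathbf F(\mathbf z)$ in every outcome, where $0<\beta\le1$. Then*
$$E\,\frac1p\log\frac{|\mathbf F(\mathbf n)|}{|\mathbf F(\mathbf z)|}\ge-\Big(4+8\log\frac1\beta\Big)\varepsilon,\qquad E\,\mathbf F(\mathbf n)^{-1}\preceq\Big(1+\frac{8\varepsilon}{\beta}\Big)\mathbf F(\mathbf z)^{-1}.$$

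Thus, when $\delta\le1/2$ in (2.1), the expected D-efficiency is at least $e^{-10\varepsilon}$. The expected asymptotic variance of every treatment contrast grows by a factor of at most $1+16\varepsilon$.

**Theorem 3.** *For arbitrarily small $\varepsilon$ there are problems with leverage $\varepsilon$ of each of the following kinds.*

*(i) There is one model, $R=2$, the quotas are disjoint, and every feasible exact allocation has E-efficiency at most $1-\sqrt{\varepsilon/2}$ and D-efficiency at most $1-\varepsilon/4$.*

*(ii) There are $K$ models with $R=1$ and $\varepsilon\log K<3$, and every exact allocation is singular in some model.*

*(iii) There is one model with $p=2$, there are two crossed families of disjoint quotas, and every exact allocation meeting both families exactly is singular.*

So the orders $\sqrt\varepsilon$ and $\varepsilon$ are optimal, and $\log(2RK)$ cannot be replaced by a function of $RK$ of smaller order. Some tolerance in the side constraints is also necessary.

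**Remark 1.** Two special cases are of independent interest. Let $\mathbf z$ lie in the base polytope of any matroid.

(a) Suppose $\sum z_i\mathbf a_i\mathbf a_i^T=\mathbf I$ and $\|\mathbf a_i\|^2\le\varepsilon\le1$. Taking $k=1$ shows that $\mathbf z$ is a convex combination of bases $U$ with $\|\sum_{i\in U}\mathbf a_i\mathbf a_i^T-\mathbf I\|\le2C\sqrt\varepsilon$. This is a Kadison–Singer theorem for matroids.

(b) Suppose each element lies in at most $R$ of some given sets $U$, each with $z(U)\le b$. Taking $\mathbf A_i=\operatorname{diag}(1_{\{i\in U\}})/b$ gives a base that meets each $U$ in $z(U)+O(\sqrt{b\log 2R}+\log 2R)$ elements. Király, Lau and Singh (2012) give an error of order $R$. Without a matroid, bounds of this logarithmic kind come from the local lemma (Harvey, 2015). □

## 3. Reserve Round-off Algorithm

### 3.1 An example where greedy round-off fails

**Example 2.** One person is taken from each of $n$ two-person households, and $p=2$. In half of the households the members have information $\operatorname{diag}(1,0)$ and $\operatorname{diag}(0,1)$; give them weights $1/4$ and $3/4$. In the other half both members have information $\operatorname{diag}(1/2,0)$; give each weight $1/2$. Then $\mathbf F(\mathbf z)=(3n/8)\mathbf I$. This is D-optimal, since the trace is the same for all feasible allocations.

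Greedy round-off starts from $\lfloor\mathbf z\rfloor=\mathbf 0$ and repeatedly adds the feasible subject who gives the largest determinant. Apart from the first choice, which is a tie, it exhausts the first kind of household first, keeping the two diagonal entries within one of each other. It ends at $\operatorname{diag}(n/2,n/4)+O(1)$. Its D-efficiency therefore tends to $\sqrt{8/9}$, although $\varepsilon=8/(3n)\to0$. □

### 3.2 The new algorithm

For noninteger $z_i$ put $\mathbf M_i=(k/\gamma)\mathbf A_i$, so that $\|\mathbf M_i\|_k\le1$. Using $\oplus$ for the block-diagonal sum, define
$$\mathbf M_i^+=\mathbf M_i\oplus\mathbf M_i,\qquad\mathbf M_i^-=\mathbf M_i\oplus(-\mathbf M_i).$$

The algorithm moves a point $\tilde{\mathbf z}\in\mathcal B$ in stages $j=j_0,\dots,1,0$, where $j_0=\lceil\log_2m\rceil$. Stage $j$ ends on the grid $2^{-j}\mathbb Z^m$. A coordinate is *live* while it is off this grid. Let $L_0$ be the set of coordinates live at the start of the stage. For $i\in L_0$, let $y_i\in[-1,1]$ be the position of $\tilde z_i$ in its grid interval, after rescaling that interval to $[-1,1]$. Every stage but the first starts at $\mathbf y=\mathbf 0$.

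We maintain a set $T\subseteq L_0$ of *tracked* coordinates, each with a *reserve* $r_i$. A matrix $\mathbf D=\mathbf D_1\oplus\mathbf D_2$ accounts for the untracked coordinates. Put
$$\mathbf Z=t\mathbf I-\mathbf D-\sum_{i\in T}(y_i\mathbf M_i^-+r_i\mathbf M_i^+),\qquad\mathbf X=\mathbf Z^{-1},\qquad q_i=\|\mathbf X^{1/2}\mathbf M_i^+\mathbf X^{1/2}\|_k .$$
With $c=3600k$ and $\rho=1/(mp)$, the potential is the value of a convex program:
$$\Psi(\mathbf y)=\min_{t,\mathbf r}\big\{t+\rho\operatorname{tr}\mathbf X:\ \mathbf Z\succ0,\ \ r_i\ge c(2-y_i^2)q_i\ \text{ for } i\in T\big\}.\tag{3.1}$$

A reserve $r_i\ge2$ pays for every possible final value of $y_i$. Such a coordinate can be dropped from $T$ *without being rounded*. When all reserves are below 2, the potential can be kept from increasing, up to third order, in most directions.

**Lemma 2.** *Suppose that $T\ne\emptyset$, $\|\mathbf M_i\|>1/m$ for $i\in T$, $\mathbf y\in[-1,1]^T$ and $\mathbf D_1+\mathbf D_2\succeq0$. Then (3.1) has a minimizer. Each minimizer determines a smooth function $\varphi$ near $\mathbf y$ with $\varphi\ge\Psi$ and $\varphi(\mathbf y)=\Psi(\mathbf y)$.*

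*Moreover, there is a fixed polynomial $\Lambda=\Lambda(m,p,k)\ge1$ such that, if $\Psi(\mathbf y)\le240\sqrt{km}+3$, then $\varphi$ is defined within distance $1/\Lambda$ of $\mathbf y$, and its third derivatives in unit directions are bounded there by $\Lambda$.*

**Lemma 3.** *If in addition the minimizer has $r_i<2$ for all $i\in T$, then the Hessian of $\varphi$ at $\mathbf y$ is negative semidefinite on a subspace of $\mathbb R^T$ of codimension at most $|T|/8$.*

The next lemma is a version of a result of Bansal and Garg (2017).

**Lemma 4.** *If a subspace $V\subseteq\mathbb R^\ell$ has dimension at least $\ell/8>0$, there is a nonzero $\boldsymbol\Sigma\succeq0$ with range in $V$ and $\boldsymbol\Sigma\preceq8\operatorname{diag}(\boldsymbol\Sigma)$.*

**Algorithm 1. Reserve round-off algorithm**

1° Set $\tilde{\mathbf z}=\mathbf z$ and $j=j_0$.

2° Start stage $j$. If $j=j_0$, set $T=\emptyset$. Otherwise set $T=\{i\in L_0:\|\mathbf M_i\|>1/m\}$ and $\mathbf D=\sum_{i\in L_0\setminus T}\mathbf M_i^+$.

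3° Update $T$ as follows.

- Remove each $i\in T$ that is no longer live, and add $y_i\mathbf M_i^-$ to $\mathbf D$.
- While $T\neq\emptyset$ and the computed minimizer of (3.1) has some $r_i\ge2$, remove this $i$, add $\mathbf M_i^+$ to $\mathbf D$, and solve (3.1) again.
- Let $\ell$ be the number of live coordinates. If $\ell<16$, set $T=\emptyset$. If $\ell=0$, go to Step 7°.

4° Let $V$ be the space of vectors $\mathbf u$, supported on the live coordinates, such that

- (a) $u(U)=0$ for each block $U$ at $\tilde{\mathbf z}$;
- (b) $\sum_ig_{ai}u_i=0$ for each row $a$ with $\sum_{i\text{ live}}|g_{ai}|>8\Delta$;
- (c) if $T\ne\emptyset$, then $\mathbf u\perp\mathbf y$, $\mathbf u_T\perp\nabla\varphi(\mathbf y)$, and $\mathbf u_T$ lies in the subspace of Lemma 3.

5° Take $\boldsymbol\Sigma=\sum_b\sigma_b\mathbf u_b\mathbf u_b^T$ from Lemma 4, with unit vectors $\mathbf u_b\in V$ and $\sigma_b>0$. Let $s_b^\pm>0$ be the longest steps from $\mathbf y$ along $\pm\mathbf u_b$ that keep $\mathbf y\in[-1,1]^{L_0}$ and $\tilde{\mathbf z}\in\mathcal B$. If $T\ne\emptyset$, cap them at $s_0=1/(m\Lambda)$.

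6° Draw $b$ with probability proportional to $\sigma_b/(s_b^+s_b^-)$. Move $\mathbf y$ by $s_b^+\mathbf u_b$ with probability $s_b^-/(s_b^++s_b^-)$, and by $-s_b^-\mathbf u_b$ otherwise. Update $\tilde{\mathbf z}$ and return to Step 3°.

7° If $j>0$, decrease $j$ by one and go to Step 2°. Otherwise report $\mathbf n=\tilde{\mathbf z}$.

### 3.3 Justification of Algorithm 1

**Lemma 5.** *Each stage is well defined and makes at most $m+m/s_0^2$ moves. Each stage $j<j_0$ ends with*
$$\Big\|\sum_{i\in L_0}y_i\mathbf M_i\Big\|\le240\sqrt{k\alpha}+33,\qquad\text{where }\alpha=\Big\|\sum_{i\in L_0}\mathbf M_i\Big\|.$$

**Theorem 4.** *The output of Algorithm 1 has properties (i)–(iii) of Theorem 1. The number of moves is bounded by a polynomial in $m$, $p$ and $k$.*

A move uses the convex program (3.1), linear algebra, a semidefinite program for Lemma 4, and the blocks and line searches of $\mathcal B$. We treat these subproblems as solved exactly and do not analyze bit complexity.

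## 4. Exact Samplers for Generalized Linear Models

In a generalized linear model, $\mathbf F_i(\boldsymbol\theta)=\nu(\mathbf h_i^T\boldsymbol\theta)\mathbf h_i\mathbf h_i^T$, where $\nu>0$ and $\mathbf h_i$ is the predictor vector of category $i$. Since $\boldsymbol\theta$ is unknown, one sample has to serve many parameter values. Assume that $\mathbf z$ is nonsingular, and write $\varepsilon(\boldsymbol\theta)$ for its leverage at $\boldsymbol\theta$.

**Corollary 2.** *(a) Consider the logistic or the Poisson log-linear model. Let $\Theta$ lie in an $s$-dimensional affine space and in a ball of that space of radius $B$ for the norm $\max_i|\mathbf h_i^T\boldsymbol\theta|$. Suppose $\varepsilon(\boldsymbol\theta)\le\varepsilon$ on $\Theta$, and let $\eta>0$. There is an $\mathbf n$ satisfying (i) and (iii) of Theorem 1 such that, in every outcome,*
$$\mathbf F(\mathbf n,\boldsymbol\theta)\succeq e^{-2\eta}(1-\delta)\,\mathbf F(\mathbf z,\boldsymbol\theta)\quad\text{for all }\boldsymbol\theta\in\Theta,$$
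*where $\delta=\delta\big(e\,\varepsilon\lceil\log2+s\log(1+2B/\eta)\rceil\big)$.*

*(b) For any generalized linear model, fix reference weights $\bar\nu_i>0$, such as the prior means used in EW designs. Suppose Corollary 1 gives $\delta\le1/2$ for the matrices $\bar\nu_i\mathbf h_i\mathbf h_i^T$. Let $\kappa(\boldsymbol\theta)$ be the ratio of the largest to the smallest of the numbers $\nu(\mathbf h_i^T\boldsymbol\theta)/\bar\nu_i$. Then, for every $\boldsymbol\theta$,*
$$E\,\frac1p\log\frac{|\mathbf F(\mathbf n,\boldsymbol\theta)|}{|\mathbf F(\mathbf z,\boldsymbol\theta)|}\ge-\{10+8\log\kappa(\boldsymbol\theta)\}\,\varepsilon(\boldsymbol\theta).$$

Part (a) gives exact versions of constrained maximin designs. Integrating part (b) against a prior bounds the loss in Bayesian D-efficiency, and the prior need not be discretized.

## 5. Exact Samplers for Multinomial Logit Models

With $J$ response categories, $\mathbf F_i$ has rank at most $J-1$. Corollary 1 therefore applies with $R=J-1$ to the baseline-category, cumulative, adjacent-categories and continuation-ratio models of Bu, Majumdar and Yang (2020).

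Under nonproportional odds with a common predictor vector $\mathbf h_i\in\mathbb R^d$, we have $p=(J-1)d$ and $\mathbf F_i=\mathbf U_i\otimes\mathbf h_i\mathbf h_i^T$. Here $\mathbf U_i$ is the information about the $J-1$ linear predictors.

**Corollary 3.** *Suppose $\kappa^{-1}\mathbf U_0\preceq\mathbf U_i\preceq\mathbf U_0$ for all $i$ and some $\mathbf U_0\succ0$. Let $e_0>0$ be the G-efficiency of $\mathbf w$ in the linear model with predictors $\mathbf h_i$. For $0<\delta\le1$, the conclusions of Corollary 1 hold with this $\delta$ whenever*
$$n\ge\frac{C'\kappa\,d\log J}{e_0\,\delta^2},$$
*where $C'$ is an absolute constant.*

A trace bound would require $n$ of order $dJ/\delta^2$, because $\sum_iz_i\operatorname{tr}\{\mathbf F(\mathbf z)^{-1}\mathbf F_i\}=p$. For bounded $\kappa/e_0$, Corollary 3 allows far fewer subjects than parameters.

## 6. Conclusion

We have shown that small leverage suffices for a constrained approximate allocation to be realized by an actual sample. Nested and matroid quotas are met exactly, and the whole information matrix is nearly preserved. This justifies solving the approximate problem even when there are more strata than participants.

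Two limitations remain. The constant $C$ in our proof is very large, so Theorem 1 settles orders of magnitude and does not give useful numerical bounds for small trials. Also, Theorem 3(ii) uses exponentially many models. We do not know whether the logarithm is needed when $RK\le1/\varepsilon$.

## Supplementary Material

### S1. Proofs

**Proof of Lemma 1.** (i) Add $[m]$ and the singletons to the family, so that it also covers the total and the nonnegativity constraints. From each tight set remove its tight proper subsets. The nonempty remainders are disjoint and have integer sums, and every tight set is a union of remainders.

(ii) Monotonicity of $f$ implies $\mathbf z\ge0$. By submodularity, tight sets are closed under union and intersection. Take a maximal chain $\emptyset=U_0\subset\dots\subset U_s=[m]$ of tight sets, and use its successive differences as blocks. Their sums are integers. If $U$ is tight, so is $(U\cap U_a)\cup U_{a-1}$, which must therefore equal $U_{a-1}$ or $U_a$. Hence $U$ is a union of blocks. □

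For Lemmas 2 and 3 we need the derivatives of $q_i$. Let $\mathbf M\succeq0$ be nonzero and $q=\|\mathbf X^{1/2}\mathbf M\mathbf X^{1/2}\|_k$. The gradient of $q$ with respect to $\mathbf X$ is
$$\boldsymbol\Gamma=q^{1-k}\mathbf M(\mathbf X\mathbf M)^{k-1}\succeq0 .$$

**Lemma 6.** *Let $\mathbf X(s)=(\mathbf Z-s\mathbf E)^{-1}$ with $\mathbf E$ symmetric, and put $\mathbf Y=\mathbf X\mathbf E\mathbf X\mathbf E\mathbf X$. At $s=0$,*
$$\dot q^{\,2}\le q\operatorname{tr}(\boldsymbol\Gamma\mathbf Y),\qquad\ddot q\le(k+1)\operatorname{tr}(\boldsymbol\Gamma\mathbf Y).$$
*For $l\le3$, the $l$th derivative of $q$ is $O\big(k^lq\,\|\mathbf X\|^l\|\mathbf E\|^l\big)$.*

**Proof.** Put $\mathbf C=\mathbf X^{1/2}\mathbf M\mathbf X^{1/2}$ and $\mathbf H=\mathbf X^{1/2}\mathbf E\mathbf X^{1/2}$. Then
$$f(s):=q(s)^k=\operatorname{tr}\big[\{\mathbf C(\mathbf I-s\mathbf H)^{-1}\}^k\big],\qquad\operatorname{tr}(\boldsymbol\Gamma\mathbf Y)=q^{1-k}\operatorname{tr}(\mathbf C^k\mathbf H^2).$$
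Expanding in $s$ gives $\dot f=k\operatorname{tr}(\mathbf C^k\mathbf H)$ and
$$\ddot f=2k\operatorname{tr}(\mathbf C^k\mathbf H^2)+k\sum_{l=1}^{k-1}\operatorname{tr}(\mathbf C^l\mathbf H\mathbf C^{k-l}\mathbf H).$$
By the Cauchy–Schwarz inequality, $\{\operatorname{tr}(\mathbf C^k\mathbf H)\}^2\le q^k\operatorname{tr}(\mathbf C^k\mathbf H^2)$. This is the first claim.

In an eigenbasis of $\mathbf C$, the $l$th term of the sum is $\sum_{a,b}c_a^lc_b^{k-l}H_{ab}^2$. By the weighted arithmetic–geometric mean inequality, it is at most $\operatorname{tr}(\mathbf C^k\mathbf H^2)$. Hence $\ddot f\le k(k+1)\operatorname{tr}(\mathbf C^k\mathbf H^2)$. Concavity of the $k$th root gives $\ddot q\le k^{-1}q^{1-k}\ddot f$, which proves the second claim.

Finally, Hölder's inequality for traces gives $|f^{(l)}|\le k(k+1)\cdots(k+l-1)f\|\mathbf H\|^l$. The chain rule gives the last claim. □

**Proof of Lemma 2.** Write $\psi_i=2-y_i^2\in[1,2]$.

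*Existence.* At a feasible point $\mathbf r\ge0$, and the two diagonal blocks of $\mathbf Z$ are positive definite with sum $2t\mathbf I-\mathbf D_1-\mathbf D_2-2\sum r_i\mathbf M_i$. Hence
$$t>0,\qquad\mathbf Z\preceq2t\mathbf I,\qquad r_i\le mt.\tag{S1}$$
The objective also bounds $\mathbf X$, so its sublevel sets in the feasible region are compact. Taking all $r_i=1$ and $t$ large gives a strictly feasible point. So a minimizer exists.

*Multipliers.* The program is convex, because matrix inversion is operator convex and $\|\cdot\|_k$ is convex and monotone on positive semidefinite matrices. Here we use $q_i=\|(\mathbf M_i^+)^{1/2}\mathbf X(\mathbf M_i^+)^{1/2}\|_k$. Thus there are $\lambda_i\ge0$ for which
$$\mathcal L=t+\rho\operatorname{tr}\mathbf X+\sum_{i\in T}\lambda_i(c\psi_iq_i-r_i)$$
is stationary in $(t,\mathbf r)$ at the minimizer, with complementary slackness. Let $\boldsymbol\Gamma_i$ be the gradient of $q_i$ with respect to $\mathbf X$, and put
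$$\mathbf W=\rho\mathbf I+c\sum_i\lambda_i\psi_i\boldsymbol\Gamma_i,\qquad\mathbf P=\mathbf X\mathbf W\mathbf X\succ0 .$$
Stationarity says that
$$\operatorname{tr}\mathbf P=1,\qquad\lambda_i=\operatorname{tr}(\mathbf P\mathbf M_i^+).\tag{S2}$$
So $0<\lambda_i\le1$, and all constraints are tight:
$$r_i=c\psi_iq_i,\qquad i\in T.\tag{S3}$$

*The function $\varphi$.* The Jacobian in $\mathbf r$ of the right side of (S3) is the matrix $\mathbf J$ with entries $J_{il}=c\psi_i\operatorname{tr}(\boldsymbol\Gamma_i\mathbf X\mathbf M_l^+\mathbf X)\ge0$. By (S2),
$$\lambda_l-\sum_i\lambda_iJ_{il}=b_l:=\rho\operatorname{tr}(\mathbf X^2\mathbf M_l^+)>0 .$$
For any vector $\boldsymbol\xi$, the triangle inequality now gives
$$\|(\mathbf I-\mathbf J)\boldsymbol\xi\|_1\ge\sum_i\lambda_i\big|\{(\mathbf I-\mathbf J)\boldsymbol\xi\}_i\big|\ge\sum_lb_l|\xi_l|.\tag{S4}$$
So $\mathbf I-\mathbf J$ is invertible. With $t$ held fixed, (S3) defines a smooth function $\mathbf r(\mathbf y')$ for $\mathbf y'$ near $\mathbf y$. Let $\varphi(\mathbf y')$ be the objective at $(t,\mathbf r(\mathbf y'))$. This point is feasible at $\mathbf y'$, so $\varphi\ge\Psi$, with equality at $\mathbf y$.

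*Uniform bounds.* Here "polynomial" refers to $m,p,k$. Suppose $\Psi(\mathbf y)\le\bar\Psi:=240\sqrt{km}+3$. By (S1),
$$(2\bar\Psi)^{-1}\mathbf I\preceq\mathbf X\preceq(\bar\Psi/\rho)\mathbf I .$$
Hence $b_l\ge\rho/(4m\bar\Psi^2)$, and (S4) bounds $(\mathbf I-\mathbf J)^{-1}$ polynomially.

Within an inverse-polynomial distance of $(\mathbf y,\mathbf r)$, the matrix $\mathbf Z$ stays above half its present value. In this neighborhood, Lemma 6 and polarization bound polynomially all derivatives of orders one to three of $\operatorname{tr}\mathbf X$ and of
$$\mathbf g(\mathbf y',\mathbf r')=\big(r_i'-c(2-y_i'^2)q_i\big)_{i\in T}.$$
Therefore $\mathbf r'\mapsto\mathbf r'-(\mathbf I-\mathbf J)^{-1}\mathbf g(\mathbf y',\mathbf r')$ has derivative of norm at most $1/2$ on a ball of inverse-polynomial radius about $\mathbf r$. It maps that ball into itself whenever $\mathbf y'$ lies in a smaller inverse-polynomial ball about $\mathbf y$. Its fixed point is $\mathbf r(\mathbf y')$, and there $\|(\partial\mathbf g/\partial\mathbf r')^{-1}\|\le2\|(\mathbf I-\mathbf J)^{-1}\|$. Differentiating $\mathbf g=\mathbf 0$ three times bounds the first three derivatives of $\mathbf r(\cdot)$, and hence of $\varphi$, polynomially. □

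**Proof of Lemma 3.** We keep the notation of the preceding proof. For $\mathbf u,\mathbf v\in\mathbb R^T$ put
$$\mathbf E=\sum_i(u_i\mathbf M_i^-+v_i\mathbf M_i^+),\qquad Q=\operatorname{tr}(\mathbf P\mathbf E\mathbf X\mathbf E),\qquad\|\mathbf u\|_*^2=\sum_i\lambda_iq_iu_i^2 .$$
With $\mathbf Y=\mathbf X\mathbf E\mathbf X\mathbf E\mathbf X\succeq0$, we also have $Q=\operatorname{tr}(\mathbf W\mathbf Y)$.

*Step 1: $Q$ has few large eigenvalues.* The quantity $Q$ is a positive semidefinite quadratic form in $(\mathbf u,\mathbf v)$. Since $\mathbf X$ is block diagonal,
$$\mathbf M_i^-\mathbf X\mathbf M_i^-=\mathbf M_i^+\mathbf X\mathbf M_i^+\preceq q_i\mathbf M_i^+ .$$
By (S2), the coefficients of $u_i^2$ and of $v_i^2$ in $Q$ are at most $\lambda_iq_i$. So the eigenvalues of $Q$ relative to $\|\mathbf u\|_*^2+\|\mathbf v\|_*^2$ sum to at most $2|T|$, and at most $|T|/8$ of them exceed 16. Under at most $|T|/8$ linear conditions on $(\mathbf u,\mathbf v)$, we therefore have
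$$Q\le16\big(\|\mathbf u\|_*^2+\|\mathbf v\|_*^2\big).\tag{S5}$$
From now on, let $\mathbf v$ be the derivative of $\mathbf r(\cdot)$ in direction $\mathbf u$. It is linear in $\mathbf u$, so (S5) holds for $\mathbf u$ in a subspace of codimension at most $|T|/8$. Fix such a $\mathbf u$. Dots denote derivatives along the straight line with direction $(\mathbf u,\mathbf v)$.

*Step 2: the reserves change slowly.* By Lemma 6,
$$c\sum_i\lambda_i\psi_i\frac{\dot q_i^{\,2}}{q_i}\le c\sum_i\lambda_i\psi_i\operatorname{tr}(\boldsymbol\Gamma_i\mathbf Y)\le Q.\tag{S6}$$
Differentiating (S3) gives
$$v_i=-2cy_iq_iu_i+c\psi_i\dot q_i .$$
Since $c\psi_iq_i=r_i<2$ and $\psi_i\ge1$, we have $|2cy_iq_i|\le4$ and $c\psi_iq_i^2\le4/c$. With (S6), this gives
$$\|\mathbf v\|_*^2\le32\|\mathbf u\|_*^2+2\sum_i(c\psi_iq_i^2)\,c\lambda_i\psi_i\frac{\dot q_i^{\,2}}{q_i}\le32\|\mathbf u\|_*^2+\frac8cQ .$$
Substituting in (S5) yields $Q\le528\|\mathbf u\|_*^2+(128/c)Q$. As $c\ge3600$,
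$$Q\le600\|\mathbf u\|_*^2.\tag{S7}$$

*Step 3: the Hessian.* By (S3), $\varphi(\mathbf y')=\mathcal L(\mathbf y',\mathbf r(\mathbf y'))$, with the multipliers held fixed. Since $\nabla_{\mathbf r}\mathcal L=\mathbf 0$ at the minimizer, the second derivative of $\mathbf r(\cdot)$ does not contribute. Hence
$$\mathbf u^T\nabla^2\varphi\,\mathbf u=\ddot{\mathcal L}=2\rho\operatorname{tr}\mathbf Y+c\sum_i\lambda_i\big(\psi_i\ddot q_i-4y_iu_i\dot q_i-2q_iu_i^2\big).$$
By Lemma 6 and $2\le k+1$,
$$2\rho\operatorname{tr}\mathbf Y+c\sum_i\lambda_i\psi_i\ddot q_i\le(k+1)Q .$$
Also $|4y_iu_i\dot q_i|\le q_iu_i^2+4\psi_i\dot q_i^{\,2}/q_i$. Using (S6) and then (S7),
$$\mathbf u^T\nabla^2\varphi\,\mathbf u\le(k+5)Q-c\|\mathbf u\|_*^2\le(3600k-c)\|\mathbf u\|_*^2=0 .\qquad\square$$

**Proof of Lemma 4.** Let $\mathbf R\succ0$. Its eigenvalues relative to $\operatorname{diag}(\mathbf R)$ sum to $\ell$, so fewer than $\ell/8$ of them exceed 8. Hence some unit vector $\mathbf u\in V$ satisfies $\mathbf u^T\mathbf R\mathbf u\le8\sum_iR_{ii}u_i^2$. That is,
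$$\operatorname{tr}[\mathbf R\{\boldsymbol\Sigma-8\operatorname{diag}(\boldsymbol\Sigma)\}]\le0\qquad\text{for }\boldsymbol\Sigma=\mathbf u\mathbf u^T .$$
By compactness, such a $\mathbf u$ exists for every $\mathbf R\succeq0$. Apply the minimax theorem to this bilinear function, over positive semidefinite $\mathbf R$ and $\boldsymbol\Sigma$ of trace one with the range of $\boldsymbol\Sigma$ in $V$. It gives one $\boldsymbol\Sigma$ that works for all $\mathbf R$. □

**Proof of Lemma 5.**

*The space $V$ is large.* Block sums are integers, so a block that contains a live coordinate contains at least two. Thus Step 4°(a) imposes at most $\ell/2$ conditions. The absolute entries in the live columns of $\mathbf G$ sum to at most $\ell\Delta$, so (b) imposes at most $\ell/8$. If $T\ne\emptyset$, then $\ell\ge16$ and $|T|\le\ell$, so (c) imposes at most $2+\ell/8\le\ell/4$. Hence $\dim V\ge\ell/8$.

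*Termination.* By (a), all tight constraints of $\mathcal B$ stay tight, and $s_b^\pm>0$. An uncapped move makes a new constraint tight. It lowers the dimension of the smallest face containing $\tilde{\mathbf z}$ in the intersection of $\mathcal B$ with the grid cell. So there are at most $m$ uncapped moves.

The set $T$ only shrinks. While it is nonempty, $\mathbf u\perp\mathbf y$, so a move of length $s$ increases $\|\mathbf y\|^2$ by $s^2$. Over these moves,
$$\sum s^2\le m.\tag{S8}$$
In particular, there are at most $m/s_0^2$ capped moves.

*An invariant.* Let $j<j_0$. Consider the stage up to the time, if any, at which the rule $\ell<16$ empties $T$. Coordinates that are not live never move again, and $y\mathbf M_i^-\preceq\mathbf M_i^+$ for $|y|\le1$. So $\mathbf D_1+\mathbf D_2\succeq0$, and
$$\sum_{i\in L_0\setminus T}y_i'\mathbf M_i^-\preceq\mathbf D\tag{S9}$$
for the present and every later position $\mathbf y'$ of the stage. Initially $\|\mathbf D\|\le1$, which proves the lemma if $T$ starts empty. Assume it does not, so that $1/m<\alpha\le m$.

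*The initial potential.* Put $\zeta=2\sqrt{c\alpha}=120\sqrt{k\alpha}$. At $\mathbf y=\mathbf 0$, take $r_i=4c/\zeta$ and $t=1+2\zeta$. Then $\mathbf Z\succeq\zeta\mathbf I$ and $q_i\le2/\zeta$, so this point is feasible. Also $\rho\operatorname{tr}\mathbf X\le2/(m\zeta)\le1$. Thus initially $\Psi\le240\sqrt{k\alpha}+2$.

*Changes in the potential.* Removing a non-live coordinate from $T$ adds $r_i\mathbf M_i^+\succeq0$ to $\mathbf Z$. Removing a coordinate with $r_i\ge2$ adds $(r_i-1)\mathbf M_i^++y_i\mathbf M_i^-\succeq0$. In both cases $\mathbf X$ and the other $q_i$ do not increase. The remaining variables stay feasible, and the objective does not increase.

As long as $\Psi\le240\sqrt{km}+3$, Lemmas 2 and 3, Step 4°(c) and Taylor's theorem show that a move of length $s\le s_0$ raises $\Psi$ by at most $\Lambda s^3\le s^2/m$. By (S8) and induction, there is always a feasible point with
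$$t+\rho\operatorname{tr}\mathbf X\le240\sqrt{k\alpha}+3 .$$

*The end of tracking.* Note that $\lambda_{\max}(\sum y_i\mathbf M_i^-)=\|\sum y_i\mathbf M_i\|$. If $T$ is emptied by individual removals, then $\mathbf D\prec t\mathbf I$, and (S9) bounds the final norm by $t$. Otherwise $T$ is emptied because $\ell<16$. At that moment $\mathbf Z\succ0$, $\mathbf r\ge0$ and (S9) give $\|\sum_{L_0}y_i\mathbf M_i\|\le t$. Afterwards at most 15 coordinates move, each by at most 2, which adds at most 30. □

**Proof of Theorems 1 and 4.** There are $j_0+1$ stages, so Lemma 5 bounds the number of moves.

(i) The point $\tilde{\mathbf z}$ stays in $\mathcal B$, and $\tilde z_i$ stays in $[\lfloor z_i\rfloor,\lceil z_i\rceil]$. In stage $j$, a coordinate of $\mathbf G\tilde{\mathbf z}$ is constant until the live absolute sum of its row is at most $8\Delta$. After that it changes by at most $8\Delta2^{-j}$. Summing over $j\ge0$ gives $16\Delta$.

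(ii) Fix an outcome. Let $\omega$ be the largest value of $\|\sum(\tilde z_i-z_i)\mathbf A_i\|$ at the end of any stage. The first stage changes this sum by at most $m2^{-j_0}\gamma\le\gamma$ in norm.

At the start of a stage $j<j_0$, we have $\tilde z_i\ge2^{-j-1}$ for $i\in L_0$, and $\sum\tilde z_i\mathbf A_i\preceq(1+\omega)\mathbf I$. Hence $\alpha\le2^{j+1}(1+\omega)k/\gamma$. The stage changes the sum by $2^{-j-1}(\gamma/k)\sum y_i\mathbf M_i$. By Lemma 5, this has norm at most
$$240\sqrt{2^{-j-1}\gamma(1+\omega)}+33\cdot2^{-j-1}\gamma .$$
Summing over the stages,
$$\omega\le580\sqrt{\gamma(1+\omega)}+34\gamma\le580\sqrt\gamma+\frac\omega2+\Big(\frac{580^2}{2}+34\Big)\gamma .$$
This gives $\omega\le C(\sqrt\gamma+\gamma)$.

(iii) Given $b$, the move in Step 6° has mean zero and second moment $s_b^+s_b^-\mathbf u_b\mathbf u_b^T$. So $\tilde{\mathbf z}$ is a martingale with a bounded number of steps, and the conditional covariance of each increment is a multiple of the current $\boldsymbol\Sigma$. The relation $\boldsymbol\Sigma\preceq8\operatorname{diag}(\boldsymbol\Sigma)$ is preserved by sums and expectations. Hence $E\mathbf n=\mathbf z$ and $\operatorname{Cov}(\mathbf n)\preceq8\operatorname{diag}\{\operatorname{Var}(n_i)\}$. Finally, $\operatorname{Var}(n_i)=\pi_i(1-\pi_i)$ by (i). □

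**Proof of Corollary 1.** Let $\mathbf A_i$ be the block-diagonal sum over the models of $\mathbf F(\mathbf z)^{-1/2}\mathbf F_i\mathbf F(\mathbf z)^{-1/2}$. Then $\sum z_i\mathbf A_i=\mathbf I$. For $k=\lceil\log(2RK)\rceil$ and noninteger $z_i$,
$$\|\mathbf A_i\|_k\le(RK)^{1/k}\varepsilon\le e\,\varepsilon .$$
For one model, take $k=1$ and use $\operatorname{tr}\mathbf A_i\le p/(ne_G)$. Now apply Theorem 1. □

**Proof of Theorem 2.** Put $\mathbf A_i=\mathbf F(\mathbf z)^{-1/2}\mathbf F_i\mathbf F(\mathbf z)^{-1/2}$ and $\mathbf H=\sum(n_i-z_i)\mathbf A_i$. Then $E\mathbf H=\mathbf 0$ and $\mathbf I+\mathbf H\succeq\beta\mathbf I$. Applying the covariance bound to each coordinate of $\mathbf H\boldsymbol\xi$, for an arbitrary vector $\boldsymbol\xi$, gives
$$E\mathbf H^2\preceq8\sum_i\pi_i\mathbf A_i^2\preceq8\varepsilon\mathbf I .$$
The second claim follows from
$$(\mathbf I+\mathbf H)^{-1}=\mathbf I-\mathbf H+\mathbf H(\mathbf I+\mathbf H)^{-1}\mathbf H\preceq\mathbf I-\mathbf H+\mathbf H^2/\beta .$$
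For the first claim, consider $\{x-\log(1+x)\}/x^2$. For $x>0$ it is at most $1/2$. For $\beta-1\le x<0$ it equals $\sum_{l\ge0}|x|^l/(l+2)\le1/2+\log(1/\beta)$. So
$$\log|\mathbf I+\mathbf H|\ge\operatorname{tr}\mathbf H-\{1/2+\log(1/\beta)\}\operatorname{tr}\mathbf H^2 .$$
Take expectations and divide by $p$. □

**Proof of Theorem 3.** (i) Let $p=2d$ and $n=d(d-1)/2$. For each pair $a<b$ in $[d]$, take two categories with a joint quota of one and information
$$(\mathbf e_a\pm\mathbf e_b)(\mathbf e_a\pm\mathbf e_b)^T\oplus(\mathbf e_a\mp\mathbf e_b)(\mathbf e_a\mp\mathbf e_b)^T .$$
With all $z_i=1/2$, we have $\mathbf F(\mathbf z)=(d-1)\mathbf I$ and $\varepsilon=2/(d-1)$. Every feasible exact allocation has
$$\mathbf F(\mathbf n)/(d-1)=(\mathbf I+\mathbf H)\oplus(\mathbf I-\mathbf H),$$
where $\mathbf H$ has zero diagonal and off-diagonal entries $\pm1/(d-1)$. The eigenvalues of $\mathbf H^2$ have mean $\varepsilon/2$. So the smallest eigenvalue of the displayed matrix is at most $1-\sqrt{\varepsilon/2}$. Its D-efficiency is
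$$|\mathbf I-\mathbf H^2|^{1/(2d)}\le(1-\varepsilon/2)^{1/2}\le1-\varepsilon/4 .$$

(ii) Take $m=2n$ and all $z_i=1/2$. For each $n$-element set $U\subset[m]$, take a one-parameter model with $F_i=1_{\{i\in U\}}$. Then $\varepsilon=2/n$ and $K\le4^n$. Any $n$ subjects miss some $U$ entirely.

(iii) Take $m=2n$, all $z_i=1/2$, and the quotas $n_i+n_{i+1}=1$ with indices modulo $2n$. Let $\mathbf F_i=\operatorname{diag}(1,0)$ for odd $i$ and $\operatorname{diag}(0,1)$ for even $i$. Then $\varepsilon=2/n$. The only exact solutions use all odd or all even categories, and both are singular. □

**Proof of Corollary 2.** (a) By the usual volume argument, $\Theta$ contains an $\eta$-net of at most $(1+2B/\eta)^s$ points. Apply Corollary 1 to this net. In both models $\log\nu$ is 1-Lipschitz. So passing from $\boldsymbol\theta$ to the nearest net point changes every $\mathbf F_i$ by a factor between $e^{-\eta}$ and $e^{\eta}$. Use this once for $\mathbf n$ and once for $\mathbf z$.

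(b) Comparing weights in the same way gives $\mathbf F(\mathbf n,\boldsymbol\theta)\succeq\mathbf F(\mathbf z,\boldsymbol\theta)/\{2\kappa(\boldsymbol\theta)\}$. Apply Theorem 2, and note that $4+8\log2<10$. □

**Proof of Corollary 3.** Put $\mathbf H=\sum z_i\mathbf h_i\mathbf h_i^T$. Then $\mathbf h_i\mathbf h_i^T\preceq\{d/(ne_0)\}\mathbf H$, so
$$\mathbf F_i\preceq\frac{d}{ne_0}\,\mathbf U_0\otimes\mathbf H\preceq\frac{\kappa d}{ne_0}\,\mathbf F(\mathbf z).$$
Apply Corollary 1 with $\varepsilon=\kappa d/(ne_0)$, $R=J-1$ and $K=1$. □
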